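# The Grothendieck property consistently implies the Nikodym property

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1984 Talagrand used the Continuum Hypothesis to construct a Boolean algebra with the Grothendieck property but without the Nikodym property. We prove that there is no such algebra after $\mathfrak c^+$ random reals are added. Its existence is therefore independent of ZFC. More generally, in this extension every dense subalgebra of a Grothendieck space $C(K)$ satisfies the uniform boundedness principle. The method also shows, in ZFC, that a Grothendieck space $C(K)$ has no proper dense Banach subalgebra.

## 1. Introduction

A Banach space is *Grothendieck* if every weak\* null sequence in its dual is weakly null. A Boolean algebra $\mathcal A$ has the *Grothendieck property* if $C(\operatorname{St}\mathcal A)$ is Grothendieck, where $\operatorname{St}\mathcal A$ is the Stone space. It has the *Nikodym property* if every pointwise bounded sequence of bounded finitely additive measures on $\mathcal A$ is bounded in variation norm.

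Both properties hold for $\sigma$-complete algebras [1, 6]. Schachermayer [11] showed that the algebra of Jordan measurable sets has the Nikodym property but not the Grothendieck property. An algebra with the Grothendieck property but not the Nikodym property has been constructed

- under CH, by Talagrand [14];
- under $\mathfrak p=\mathfrak c$, by Sobota and Zdomskyy [12];
- in a forcing extension in which it has size $\omega_1<\mathfrak c$, by Głodkowski and Widz [5].

Whether one exists in ZFC has remained open; see [5, Question 1.4] and [13]. We settle this problem.

**Theorem A.** *After adding at least $\mathfrak c^+$ random reals to any model of ZFC, every Boolean algebra with the Grothendieck property has the Nikodym property. Hence, if ZFC is consistent, this implication is independent of ZFC.*

The Vitali–Hahn–Saks property is the conjunction of the two properties [11]. In these models it is thus equivalent to the Grothendieck property.

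We use only one feature of the extension. A family of sets is *point-countable* if each point lies in at most countably many of its members.

> **(PC)** For every point-countable family of subsets of $2^{\mathbb N}$, the usual product measure extends to a countably additive measure on a $\sigma$-algebra containing that family.

This axiom also holds if $\mathfrak c$ is real-valued measurable. Our main analytic result is not restricted to Boolean algebras. Scalars may be real or complex, and subalgebras need not be self-adjoint.

**Theorem B.** *Assume* (PC). *Let $K$ be a compact Hausdorff space such that $C(K)$ is Grothendieck, and let $R$ be a dense subalgebra of $C(K)$. Then every sequence of Radon measures that is pointwise bounded on $R$ is norm bounded. That is, $R$ is barrelled.*

**Theorem C (ZFC).** *If $C(K)$ is Grothendieck, then every continuous homomorphism with dense range from a Banach algebra into $C(K)$ is onto.*

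For compact F-spaces, Theorem C goes back to Badé and Curtis [2].

**Idea of the proof.** Suppose that an unbounded sequence of measures $\psi_k$ tends to zero on $R$. Cut a small set into $M$ cells and give the cells random signs. The Grothendieck property supplies $G\in R$ correlated with the signs, and (PC) lets us treat $G$ as a random variable. Let $u_y$ be the covariance of $G$ with the $y$-th sign. Bessel's inequality gives $\sum_y|u_y|^2\le1$ pointwise. Consequently, for a typical $y$, a product of three such functions is concentrated on a set of measure $O(1/M)$.

We would like to average the estimates for $\psi_k(aG_1G_2G_3)$, $a\in R$, and obtain a weak\* null sequence that is not uniformly integrable. However, these estimates hold only outside exceptional events, whose probabilities tend to zero at an uncontrolled rate. Section 3 overcomes this. After conditioning on a small amount of information, trilinear forms have approximately Gaussian fourth moments. Smallness in probability then implies smallness in $L^2$, which survives averaging.

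**Conventions.** We write $\mu(f)=\int f\,d\mu$, and $\mathcal U$ for the set of Borel functions on $K$ bounded by $1$ in modulus. A random variable is *simple* if it takes finitely many values. Hilbert spaces are real; a complex $L^2$ carries the inner product $\operatorname{Re}\int f\bar g$. The Hilbert norm of a vector, and the Hilbert–Schmidt norm of a tensor or operator, are denoted by $\|\cdot\|_2$. Relative entropy is denoted by $\mathrm{KL}$.

The Dunford–Pettis theorem gives the following form of the Grothendieck property.

> **(G)** Let $C(K)$ be Grothendieck, $R$ a dense subspace, and $\lambda$ a Radon probability measure. Let $\nu_j\ll\lambda$ be a bounded sequence with $\nu_j(a)\to0$ for all $a\in R$. Then $(\nu_j)$ is weakly null, and its densities are uniformly integrable. In particular, $|\nu_j|(Z_j)\to0$ whenever $\lambda(Z_j)\to0$.

## 2. The measure extension axiom

The following argument adapts Carlson's proof [3] that Lebesgue measure can consistently be extended to any countable family of sets. For the standard facts on random forcing, see [7].

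**Proposition 2.1.** *If $\kappa\ge\mathfrak c^+$, the measure algebra of $2^\kappa$ forces* (PC).

*Proof.* Let $x\in2^\kappa$ be the generic point. Let $\vartheta$ be an ordinal, and let $\dot F$ name a function from $2^{\mathbb N}$ to the countable subsets of $\vartheta$. It suffices to find, in $V[x]$, an extension of the product measure that measures all the sets $\{s:\gamma\in F(s)\}$, $\gamma<\vartheta$.

Work first in $V$. Choose injections $e_\alpha:\mathbb N\to\kappa$, $\alpha<\mathfrak c^+$, with disjoint ranges, and let $s_\alpha=x\circ e_\alpha$. By the countable chain condition, $F(s_\alpha)$ is forced to be contained in a countable set $T_\alpha\in V$. Its characteristic function on $T_\alpha$ is given by a Borel function of $x|S_\alpha$, for some countable $S_\alpha\supseteq\operatorname{ran}e_\alpha$.

By the $\Delta$-system lemma we may pass to $\mathfrak c^+$ indices for which the $S_\alpha$ and the $T_\alpha$ form $\Delta$-systems, with roots $S$ and $T$, and $\operatorname{ran}e_\alpha\cap S=\varnothing$. Enumerate $S_\alpha\setminus S$, and so identify $x|(S_\alpha\setminus S)$ with a point $z_\alpha\in2^{\mathbb N}$. There are only $\mathfrak c$ Borel maps. After a further thinning, a single Borel map $b\in V$ therefore satisfies
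$$
(s_\alpha,\ 1_{F(s_\alpha)}|T)=b(x|S,z_\alpha)
$$
for all remaining $\alpha$. Its first component just selects a subsequence of the coordinates of $z_\alpha$.

In $V[x]$, let $\tilde b(z)\in2^{\mathbb N}\times2^\vartheta$ be $b(x|S,z)$ extended by zeros outside $T$. Let $\rho$ be the image of the product measure under $\tilde b$, defined on the product $\sigma$-algebra. Its first marginal is the product measure. Put $\Theta(s)=(s,1_{F(s)})$. We claim that every set $B$ with $\rho(B)>0$ meets the range of $\Theta$.

Among the coordinates in $\vartheta$, the set $B$ depends only on those in $T\cup T'$, for a countable $T'\in V$ disjoint from $T$. The Borel set $\tilde b^{-1}(B)$ has positive measure, and it is coded in $V[x|S']$ for a countable $S'\in V$ containing $S$. Choose in $V$ distinct indices $\alpha_n$ with
$$
S_{\alpha_n}\cap S'=S,\qquad T_{\alpha_n}\cap T'=\varnothing .
$$
The sequence $(z_{\alpha_n})$ is random over $V[x|S']$, so $\tilde b(z_{\alpha_n})\in B$ for some $n$. The point $\Theta(s_{\alpha_n})$ agrees with $\tilde b(z_{\alpha_n})$ on all coordinates on which $B$ depends. This proves the claim.

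It follows that $P(\Theta^{-1}B)=\rho(B)$ is well defined and countably additive. This is the required extension. ∎

## 3. Regular random vectors

Sections 3–6 are in ZFC. Let $t>0$. Call a simple centered random vector $X$ in a Hilbert space *$t$-regular* if
$$
\mathbb E e^{\langle v,X\rangle}\le e^{\|v\|_2^2/(2t)},
\qquad
\operatorname{Var}\langle AX,X\rangle\le\frac{4\|A\|_2^2}{t^2}
\tag{3.1}
$$
for all vectors $v$ and all Hilbert–Schmidt operators $A$.

The first inequality implies $\|\operatorname{Cov}X\|_{\rm op}\le1/t$. Orthogonal projections preserve $t$-regularity. If $X'$ is an independent copy of $X$, then $X-X'$ is $(t/2)$-regular. Indeed, the first inequality is immediate, and
$$
\langle A(X-X'),X-X'\rangle=\langle AX,X\rangle+\langle AX',X'\rangle-\langle(A+A^*)X,X'\rangle
$$
is a sum of three uncorrelated terms, each of variance at most $4\|A\|_2^2/t^2$.

The next lemma is inspired by Eldan's decomposition theorem [4], which controls the covariance of the components at a log-determinant cost in entropy. We use the log-determinant as a variational penalty, and this gives both inequalities in (3.1).

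**Lemma 3.1.** *Let $P$ be a probability measure of full support on a finite set, and let $W$ map that set into a Hilbert space. For each $t>0$ there is a finite convex decomposition $P=\sum_cp_cP_c$ such that $W-\mathbb E_{P_c}W$ is $t$-regular under every $P_c$, and*
$$
\sum_cp_c\,\mathrm{KL}(P_c\|P)\le t\,\mathbb E_P\|W\|_2^2 .
$$

*Proof.* We may assume that the Hilbert space is finite-dimensional. On the simplex of probability measures put
$$
L(\nu)=\log\det(I+t\operatorname{Cov}_\nu W),\qquad
F(\nu)=\sum_\omega\nu(\omega)\log\nu(\omega)+L(\nu).
$$
Since $F$ is continuous, the value of its convex envelope at $P$ equals $\sum_cp_cF(P_c)$ for some finite decomposition $P=\sum_cp_cP_c$ with all $p_c>0$. This value is at most $F(P)$, and $L\ge0$. Hence
$$
\sum_cp_c\,\mathrm{KL}(P_c\|P)\le L(P)\le t\,\mathbb E_P\|W\|_2^2 .
$$
The convex envelope has a supporting affine function $\ell$ at the interior point $P$. Then $\ell\le F$, with equality at every $P_c$.

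Fix $\nu=P_c$. It minimizes $F-\ell$. It has full support, because $L$ is smooth and $u\log u$ has slope $-\infty$ at $0$. Thus $\ell$ is the tangent to $F$ at $\nu$. Put
$$
X=W-\mathbb E_\nu W,\qquad C=\mathbb E_\nu X\otimes X,\qquad Q=t(I+tC)^{-1}.
$$
For another probability measure $\nu'$, put $d=\mathbb E_{\nu'}X$ and $B=\mathbb E_{\nu'}X\otimes X-C$. The covariance under $\nu'$ is $C+B-d\otimes d$. The inequality $F(\nu')\ge\ell(\nu')$ therefore reads
$$
\mathrm{KL}(\nu'\|\nu)+\log\det\!\big(I+Q^{1/2}(B-d\otimes d)Q^{1/2}\big)-\operatorname{Tr}(QB)\ge0 .
\tag{3.2}
$$

Take $\nu'=(1+\varepsilon h)\nu$, where $\mathbb E_\nu h=0$. The terms of order $\varepsilon^2$ in (3.2) give
$$
2\langle Qd_h,d_h\rangle+\|Q^{1/2}B_hQ^{1/2}\|_2^2\le\mathbb E_\nu h^2,
\tag{3.3}
$$
where $d_h=\mathbb E_\nu hX$ and $B_h=\mathbb E_\nu h\,X\otimes X$.

Let $e$ be a unit eigenvector of $C$ with eigenvalue $\beta$. For $h=\langle e,X\rangle$, (3.3) gives $2t\beta^2/(1+t\beta)\le\beta$, so $t\beta\le1$. Hence $Q\ge(t/2)I$. Now (3.3) yields $\|B_h\|_2\le(2/t)(\mathbb E_\nu h^2)^{1/2}$ for every centered $h$. If $h$ is $\langle AX,X\rangle$ minus its mean, then $\mathbb E_\nu h^2=\langle A,B_h\rangle$. The second inequality in (3.1) follows.

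Finally, (3.2) and $\log\det(I+Y)\le\operatorname{Tr}Y$ give $\mathrm{KL}(\nu'\|\nu)\ge\langle Qd,d\rangle\ge t\|d\|_2^2/2$. Taking $\nu'$ proportional to $e^{\langle v,X\rangle}\nu$, we obtain
$$
\log\mathbb E_\nu e^{\langle v,X\rangle}=\langle v,d\rangle-\mathrm{KL}(\nu'\|\nu)\le\frac{\|v\|_2^2}{2t}. \qquad∎
$$

For a centered $X$, write $T_n=\mathbb EX^{\otimes n}$ and $C=T_2$. The fourth cumulant of $X$ is the symmetric tensor
$$
\kappa_4(X)_{ijkl}=(T_4)_{ijkl}-C_{ij}C_{kl}-C_{ik}C_{jl}-C_{il}C_{jk}.
$$
The contraction estimate in the next proof is of the kind used in the fourth moment theorem of Nualart and Peccati [9].

**Lemma 3.2.** *If $X$ is $t$-regular and $\|X\|_2\le2$ always, then $\|\kappa_4(X)\|_2=o(1/t)$ as $t\to\infty$, uniformly in $X$ and in the Hilbert space.*

*Proof.* For an independent copy $X'$, the variable $\langle X,X'\rangle$ is subgaussian with variance parameter $4/t$. The usual moment bound gives
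$$
\|T_{2m}\|_2^2=\mathbb E\langle X,X'\rangle^{2m}\le2\,m!\,(8/t)^m .
\tag{3.4}
$$
Put $a=t\kappa_4(X)$. By (3.4), $\|a\|_2=O(1)$. For $r=1,2,3$, let $a_r$ be $a$ regarded as an operator from $r$-tensors to $(4-r)$-tensors. We claim that
$$
\|a_2\|_{\rm op}\le6/t,\qquad \|a_1\|_{\rm op}=\|a_3\|_{\rm op}=O(t^{-1/4}).
\tag{3.5}
$$
The first bound follows from (3.1) and the identity
$$
\langle\kappa_4(X),A\otimes B\rangle=\operatorname{Cov}\big(\langle AX,X\rangle,\langle BX,X\rangle\big)-\langle CAC,B+B^*\rangle .
$$
For the second, let $v$ be a unit vector and $w$ a unit $3$-tensor. By Cauchy–Schwarz,
$$
|\langle T_4,v\otimes w\rangle|\le\|C\|_{\rm op}^{1/2}\|T_6\|_2^{1/2}=O(t^{-5/4}).
$$
Each of the other three terms of $\kappa_4(X)$ contributes at most $\|C\|_{\rm op}\|C\|_2=O(t^{-3/2})$. This proves (3.5). In particular,
$$
\langle a,tT_4\rangle=\|a\|_2^2+3t\langle a,C\otimes C\rangle=\|a\|_2^2+O(1/t).
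\tag{3.6}
$$

Fix an even integer $p$, and let $\operatorname{Sym}$ denote averaging over all permutations of the indices. By Jensen's inequality,
$$
\langle a,tT_4\rangle^p\le t^p\,\mathbb E\langle a,X^{\otimes4}\rangle^p=t^p\langle\operatorname{Sym}a^{\otimes p},T_{4p}\rangle .
$$
Together with (3.4), this gives
$$
\langle a,tT_4\rangle^{2p}\le2\,(2p)!\,64^p\,\|\operatorname{Sym}a^{\otimes p}\|_2^2 .
\tag{3.7}
$$

The last squared norm is the average of $\langle a^{\otimes p},\pi a^{\otimes p}\rangle$ over all permutations $\pi$ of $4p$ indices. Exactly $p!\,24^p$ permutations map the $p$ blocks of four indices onto blocks. Each of them contributes $\|a\|_2^{2p}$.

For any other permutation, some copy of $a$ on the left shares exactly $r\in\{1,2,3\}$ indices with some copy on the right. Contracting these two copies gives a tensor of norm at most $\|a_r\|_{\rm op}\|a\|_2$. Absorb the remaining copies one at a time, each time contracting all common indices. By Cauchy–Schwarz, each step multiplies the norm by at most $\|a\|_2$. Thus (3.5) gives
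$$
\|\operatorname{Sym}a^{\otimes p}\|_2^2\le\frac{p!\,24^p}{(4p)!}\|a\|_2^{2p}+O_p(t^{-1/4}).
\tag{3.8}
$$

Suppose that $\|a\|_2\to\alpha$ along a sequence of examples with $t\to\infty$. Since $(4p)!\ge(2p)!\,(p!)^2$, relations (3.6)–(3.8) imply
$$
\alpha^{4p}\le\frac{2\cdot1536^p}{p!}\,\alpha^{2p}
$$
for every even $p$. Hence $\alpha=0$. ∎

**Lemma 3.3.** *For every $\zeta>0$, the following holds for all sufficiently large $t$. Let $\mu$ be any probability measure, and let $Y_1,Y_2,Y_3$ be independent $t$-regular vectors in $L^2(\mu)$ with $\|Y_i\|_\infty\le2$. Let $\|f\|_\infty\le1$, and put*
$$
\Phi=\operatorname{Re}\mu(fY_1Y_2Y_3),\qquad\sigma^2=\mathbb E\Phi^2 .
$$
*If $\sigma^2\ge\zeta/t$, then $\Pr(|\Phi|\ge\sigma/2)\ge1/8$.*

*Proof.* Put $V=\overline{fY_2Y_3}$, $C=\operatorname{Cov}Y_1$ and $q=\langle CV,V\rangle$. Then $\Phi=\langle Y_1,V\rangle$, so $\mathbb Eq=\sigma^2$ and
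$$
\mathbb E\Phi^4=3\,\mathbb Eq^2+\langle\kappa_4(Y_1),\mathbb EV^{\otimes4}\rangle .
$$
Given $Y_3$, we have $V=TY_2$ for a real-linear operator $T$ of norm at most $2$. Hence
$$
\|\mathbb EV^{\otimes4}\|_2\le16\|\mathbb EY_2^{\otimes4}\|_2=O(1/t),
$$
and the cumulant term is $o(t^{-2})$ by Lemma 3.2. Also, by (3.1) and (3.4),
$$
\operatorname{Var}(q\mid Y_3)\le4t^{-2}\|T^*CT\|_2^2=O(t^{-3}).
$$
The same bound holds with $Y_2$ and $Y_3$ interchanged. By the Efron–Stein inequality, $\operatorname{Var}q=O(t^{-3})$.

Thus $\mathbb E\Phi^4\le3\sigma^4+o(t^{-2})\le4\sigma^4$ for large $t$. The Paley–Zygmund inequality gives $\Pr(\Phi^2\ge\sigma^2/4)\ge9/64$. ∎

## 4. Concentrated measures from triple products

An *$(M,D)$-pair* is a simple random element $(G,S)$ of $\mathcal U\times\{-1,1\}^M$ such that $\Pr(S=s)\le D2^{-M}$ for all $s$. The dependence between $G$ and $S$ is arbitrary.

**Proposition 4.1.** *Given $B,D\ge1$ and $0<\delta<1$, there is an integer $M$ with the following property. Let $\mu,\pi_1,\dots,\pi_M$ be Radon probability measures on $K$ with $\pi_y\le BM\mu$. Let $(G_i,S_i)$, $i=1,2,3$, be independent $(M,D)$-pairs, and put*
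$$
h_y=\prod_{i=1}^3\mathbb E[S_{iy}G_i],\qquad
\Gamma=\frac1M\sum_{y=1}^M\operatorname{Re}\pi_y(h_y).
$$
*Then there are a Borel set $Z$ and a simple random element $(\mathbf y,w)$ of $\{1,\dots,M\}\times\mathcal U$ such that, with $v$ denoting the random measure $BMw\mu$:*

1. $\mathbb E\operatorname{Re}\pi_{\mathbf y}(w)\ge\Gamma-\delta$;
2. $\mu(Z)\le\delta$ *and* $\mathbb E\,|v|(K\setminus Z)\le\delta$;
3. *for every $f\in\mathcal U$,*
$$
\Pr(|v(f)|>\delta)\le\delta+128\Pr\big(|\mu(fG_1G_2G_3)|>1/M\big).
$$

It is essential that the constant $128$ does not depend on $B$, $D$ or $\delta$.

*Proof.* Choose $N$ with $5/N\le(\delta/12)^2$. Then choose $\theta>0$ and an integer $L$ such that
$$
B\theta N+\frac N{L\theta^2}\le\frac{\delta^2}4 .
\tag{4.1}
$$
Put $\xi=\delta^2/(2BL)$. Let $M$ be a multiple of $L$, sufficiently large in terms of these constants and $D$, and put $t=M/N$.

*Step 1: conditioning.* Apply Lemma 3.1 to $(G_i,M^{-1/2}S_i)\in L^2(\mu)\oplus\mathbb R^M$, whose squared norm is at most $2$. We obtain a random label $c_i$, given which this vector, centered, is $t$-regular. Take the three triples $(c_i,G_i,S_i)$ to be independent. Define
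$$
m_i=\mathbb E[S_i\mid c_i],\qquad \tilde S_i=S_i-m_i,\qquad
u_{iy}=\mathbb E[\tilde S_{iy}G_i\mid c_i],\qquad w_y=u_{1y}u_{2y}u_{3y}.
$$
Regularity gives $\operatorname{Cov}(S_i\mid c_i)\le NI$. By Cauchy–Schwarz, at every point of $K$,
$$
|u_{iy}|\le1,\qquad\sum_y|u_{iy}|^2\le N .
\tag{4.2}
$$

Let $P$ be the law of $(G_i,S_i)$, and $P_c$ its law given $c_i=c$. For $m\in\mathbb R^M$ we have $\mathbb E_Pe^{\langle m,S_i\rangle}\le De^{\|m\|_2^2/2}$. Take $m=m_i(c)$ and apply the entropy inequality $\mathbb E_{P_c}F\le\mathrm{KL}(P_c\|P)+\log\mathbb E_Pe^F$ to $F=\langle m,S_i\rangle$. This gives
$$
\|m_i(c)\|_2^2\le2\,\mathrm{KL}(P_c\|P)+2\log D .
$$
The average relative entropy is at most $2t$. Hence, for large $M$,
$$
\frac1M\sum_y\mathbb E|m_{iy}|\le\Big(\frac4N+\frac{2\log D}M\Big)^{1/2}\le\frac\delta{12}.
$$
Since $\|\mathbb Eu_{iy}-\mathbb E[S_{iy}G_i]\|_\infty\le\mathbb E|m_{iy}|$, independence yields
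$$
\frac1M\sum_y\mathbb E\operatorname{Re}\pi_y(w_y)\ge\Gamma-\frac\delta4 .
\tag{4.3}
$$

*Step 2: localization.* Put $q_{iy}=(\mathbb E|u_{iy}|^2)^{1/2}$ and $Z_y=\{q_{1y}>\theta\}$. These objects are not random. Pointwise, $\mathbb E|w_y|\le q_{1y}q_{2y}q_{3y}$ and $\sum_yq_{iy}^2\le N$. Therefore
$$
\sum_y\mu(Z_y)\le\frac N{\theta^2},\qquad
\sum_y\mathbb E\int_{K\setminus Z_y}|w_y|\,d\mu\le\theta N .
\tag{4.4}
$$
Partition $\{1,\dots,M\}$ into $L$ sets of equal size. For each part $I$ put
$$
\gamma(I)=\frac1{|I|}\sum_{y\in I}\mathbb E\operatorname{Re}\pi_y(w_y),\qquad
\beta(I)=\sum_{y\in I}\mu(Z_y)+\frac{BM}{|I|}\sum_{y\in I}\mathbb E\int_{K\setminus Z_y}|w_y|\,d\mu .
$$
By (4.1) and (4.4), the average of $\beta(I)$ over the parts is at most $\delta^2/4$. By (4.3), some part satisfies
$$
\gamma(I)-\frac3\delta\,\beta(I)\ge\Gamma-\delta .
$$
As $\gamma(I)\le1$ and $\Gamma-\delta\ge-2$, this part has $\beta(I)\le\delta$.

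Let $\mathbf y$ be uniform on $I$ and independent of the labels. Put $w=w_{\mathbf y}$ and $Z=\bigcup_{y\in I}Z_y$. Then (1) and (2) hold.

*Step 3: proof of (3).* Fix $f\in\mathcal U$. We claim that, for each value of $c=(c_1,c_2,c_3)$,
$$
\sum_y|\operatorname{Re}\mu(fw_y)|>\xi
\quad\Longrightarrow\quad
\Pr\big(|\mu(fG_1G_2G_3)|>1/M\ \big|\ c\big)\ge\frac1{64}.
\tag{4.5}
$$
Work conditionally on $c$; the three pairs remain independent. Let $G_i'$ be independent copies of the $G_i$. The differences $Y_i=G_i-G_i'$ are $(t/2)$-regular, and $\mathbb E[\tilde S_{iy}Y_i]=u_{iy}$. Let $\varepsilon_y\in\{-1,1\}$ be the sign of $\operatorname{Re}\mu(fw_y)$, and put
$$
\Phi=\operatorname{Re}\mu(fY_1Y_2Y_3),\qquad
\Psi=\sum_y\varepsilon_y\tilde S_{1y}\tilde S_{2y}\tilde S_{3y}.
$$
Under the hypothesis of (4.5) we have $\mathbb E\Phi\Psi>\xi$. The covariance bound for $S_1$ gives $\mathbb E\Psi^2\le NM$. Hence
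$$
\sigma^2:=\mathbb E\Phi^2\ge\frac{\xi^2}{NM}=\frac{\xi^2/(2N^2)}{t/2}.
$$
For large $M$, Lemma 3.3 applies and $\sigma/2>8/M$. Thus $\Pr(|\Phi|>8/M)\ge1/8$. But $\Phi$ is a signed sum of eight variables, each distributed as $\operatorname{Re}\mu(fG_1G_2G_3)$. A union bound proves (4.5).

Apply (4.5) to $f$ and, in the complex case, also to $if$. We obtain
$$
\Pr\Big(\sum_y|\mu(fw_y)|>2\xi\Big)\le128\Pr\big(|\mu(fG_1G_2G_3)|>1/M\big).
$$
For every $c$ outside the event on the left, $\mathbb E[\,|v(f)|\mid c\,]\le2BL\xi=\delta^2$. Markov's inequality gives (3). ∎

## 5. From a random measure to a single measure

We use Grothendieck's inequality in its factorization form; see [10, §2]. If $b$ is a bounded bilinear form on $C(K_1)\times C(K_2)$, there are probability measures $m_1,m_2$ such that
$$
|b(f,z)|\le2\|b\|\,\|f\|_{L^2(m_1)}\|z\|_{L^2(m_2)}\quad\text{for all }f,z .
$$
The bounded Borel functions on $K$ form a space isometric to some $C(K_1)$. The next proof is a change of density in the style of Lewis and Maurey.

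**Lemma 5.1.** *Let $v$ be a simple random Radon measure on $K$. Suppose that $|v(g)|\ge\eta>0$ almost surely, for some fixed $g\in\mathcal U$. Then some linear combination $\nu$ of the values of $v$ satisfies $1/3\le\|\nu\|\le1$ and*
$$
|\nu(f)|\le\frac\varepsilon\eta+\Pr(|v(f)|>\varepsilon)^{1/2}\qquad(f\in\mathcal U,\ \varepsilon>0).
$$

*Proof.* Let $v$ take the values $v_1,\dots,v_n$ with probabilities $p_i>0$. Call $b\in[0,\infty)^n$ *feasible* if
$$
\sum_ip_ib_i^2|v_i(f)|^2\le1\quad\text{for all }f\in\mathcal U .
$$
Feasibility implies $\sum_ip_ib_i^2\le\eta^{-2}$. So the feasible set is compact, and it contains strictly positive vectors. Choose a feasible $b$ maximizing $\prod_ib_i^{p_i}$.

Among the measures $\sum_ip_ib_iz_iv_i$ with $|z_i|\le1$, let $\nu$ have maximal norm $\beta$. Then $\beta>0$ and $|\nu(f)|\le\sum_ip_ib_i|v_i(f)|$. Cauchy–Schwarz gives $\beta\le1$. Splitting the sum according to whether $|v_i(f)|\le\varepsilon$ gives the stated estimate for $\nu(f)$.

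It remains to show that $\beta\ge1/3$. The bilinear form $(f,z)\mapsto\sum_ip_ib_iz_iv_i(f)$ has norm $\beta$. Grothendieck's inequality supplies a probability vector $(q_i)$ for its second variable. Put $d_i=(1+q_i/p_i)/2$, so that $\sum_ip_id_i=1$ and $q_i\le2p_id_i$. For $f\in\mathcal U$ and all $z$,
$$
\Big|\sum_ip_ib_iz_iv_i(f)\Big|\le3\beta\Big(\sum_ip_id_i|z_i|^2\Big)^{1/2}.
$$
By duality, the vector with entries $b_i/(3\beta\sqrt{d_i})$ is feasible. Maximality of $b$ and the arithmetic–geometric mean inequality now give
$$
1\le3\beta\prod_id_i^{p_i/2}\le3\beta. \qquad∎
$$

## 6. The obstruction

Throughout this section, assume:

> $(*)$ $C(K)$ is Grothendieck, $R$ is a dense subalgebra, and $\varphi_n$ are nonzero Radon measures with $\|\varphi_n\|\to\infty$ and $\varphi_n(a)\to0$ for every $a\in R$.

All sequences are indexed by positive integers.

### 6.1. Cells

Put $\lambda=\sum_n2^{-n}|\varphi_n|/\|\varphi_n\|$. By (G), the measures $\varphi_n/\|\varphi_n\|$ are weakly null and have uniformly integrable densities. So a subsequence of $|\varphi_n|/\|\varphi_n\|$ converges on all Borel sets to a probability measure $\tau\ll\lambda$. Weak nullity implies that $\tau$ vanishes on points. Being Radon, $\tau$ is atomless.

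Let $M_k$ be given by Proposition 4.1 for
$$
B=2^{k+2},\qquad D=2^k,\qquad\delta=2^{-k}.
$$
Choose pairwise disjoint Borel sets $H_{ky}$, for $k\ge1$ and $1\le y\le M_k$, with $\tau(H_{ky})=2^{-k}/M_k$. Then choose a subsequence $\psi_k=\varphi_{n_k}$ such that, with $\tau_k=|\psi_k|/\|\psi_k\|$,
$$
\|\psi_k\|\ge M_k,\qquad\tau_k(H_{ky})\ge2^{-k-1}/M_k\quad(y\le M_k).
$$
Put $\lambda_k=(\lambda+\tau_k)/2$, and write
$$
\psi_k=2\|\psi_k\|\,r_k\lambda_k\quad\text{with } r_k\in\mathcal U .
\tag{6.1}
$$
Let $\pi_{ky}$ be $\tau_k$ conditioned on $H_{ky}$. Since $\tau_k=2|r_k|\lambda_k$, there is $g_{ky}\in\mathcal U$, vanishing outside $H_{ky}$, such that
$$
\pi_{ky}=2^{k+2}M_k\,g_{ky}r_k\lambda_k .
\tag{6.2}
$$
All these measures are absolutely continuous with respect to $\lambda$.

### 6.2. Systems

The Grothendieck property supplies functions correlated with given signs only along a subsequence of the levels $k$. We need three independent functions that work at the same levels. To arrange this, we average over levels with disjointly supported probability measures on $\mathbb N$. Sequences of this kind also underlie the description of the bounded Josefson–Nissenzweig property by Marciszewski and Sobota [8].

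**Definition.** An *$m$-system* consists of:

- probability measures $\alpha_j$ on $\mathbb N$ with finite supports $J_j$, where $\max J_j<\min J_{j+1}$;
- for each $k\in\bigcup_jJ_j$, independent $(M_k,2^k)$-pairs $(G_i^k,S_i^k)$, $1\le i\le m$.

Write
$$
\Pi_k=\prod_{i\le m}G_i^k,\qquad h_{ky}=\prod_{i\le m}\mathbb E[S^k_{iy}G^k_i],\qquad
\Gamma_k=\frac1{M_k}\sum_y\operatorname{Re}\pi_{ky}(h_{ky}).
$$
We require that
$$
e_j(a):=\sum_k\alpha_j(k)\,\mathbb E\min\{1,|\psi_k(a\Pi_k)|\}\longrightarrow0\quad\text{for all }a\in R\cap\mathcal U,
\tag{S1}
$$
$$
\liminf_j\sum_k\alpha_j(k)\Gamma_k>0 .
\tag{S2}
$$

Note that $k\ge j$ for $k\in J_j$. Taking $\alpha_j$ to be the point mass at $j$ gives a $0$-system, with empty products equal to $1$.

**Proposition 6.1.** *There is no $3$-system.*

*Proof.* Suppose there is one. At each level $k\in\bigcup_jJ_j$, apply Proposition 4.1 with $\mu=\lambda_k$; this is permitted by (6.2). We obtain $Z_k$, $(\mathbf y_k,w_k)$ and $v_k=2^{k+2}M_kw_k\lambda_k$.

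Define a simple random measure $V_j$ by choosing $k$ with law $\alpha_j$, independently of everything else, and setting $V_j=r_kv_k$. Put $Z^j=\bigcup_{k\in J_j}Z_k$. Since $\lambda\le2\lambda_k$, conclusion (2) gives
$$
\lambda(Z^j)\to0,\qquad\mathbb E\,|V_j|(K\setminus Z^j)\to0 .
\tag{6.3}
$$

Let $a\in R\cap\mathcal U$. By (6.1), the inequality $|\lambda_k(ar_k\Pi_k)|>1/M_k$ implies $|\psi_k(a\Pi_k)|>1$. Conclusion (3), with $f=ar_k$, therefore gives
$$
\Pr(|V_j(a)|>2^{-j})\le2^{-j}+128\,e_j(a)\longrightarrow0 .
\tag{6.4}
$$

By conclusion (1) and (S2), there is $\eta>0$ such that, for all large $j$, the variable $\operatorname{Re}\pi_{k\mathbf y_k}(w_k)$ has mean at least $2\eta$ when $k$ has law $\alpha_j$. It is at most $1$, so it is at least $\eta$ with probability at least $\eta$. By (6.2),
$$
\pi_{k\mathbf y_k}(w_k)=V_j(g_{k\mathbf y_k}).
$$

Consider the functions $g=\sum_{k\in J_j}\sum_y\pm g_{ky}$. They belong to $\mathcal U$, because the cells are disjoint. For each outcome, changing the sign at $(k,\mathbf y_k)$ shows that $|V_j(g)|\ge|V_j(g_{k\mathbf y_k})|$ for at least half of the sign choices. Thus some fixed $g_j\in\mathcal U$ satisfies
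$$
\Pr(|V_j(g_j)|\ge\eta)\ge\eta/2 .
$$

Apply Lemma 5.1 to $V_j$ conditioned on this event. We obtain measures $\nu_j\ll\lambda$ with $1/3\le\|\nu_j\|\le1$ and the following property: if $f_j\in\mathcal U$ and $V_j(f_j)\to0$ in probability, then $\nu_j(f_j)\to0$.

Choose $f_j\in\mathcal U$ vanishing on $Z^j$ with $\nu_j(f_j)=|\nu_j|(K\setminus Z^j)$. By (6.3), $|\nu_j|(K\setminus Z^j)\to0$. By (6.4), $\nu_j$ tends to zero on $R$, so (G) gives $|\nu_j|(Z^j)\to0$. This contradicts $\|\nu_j\|\ge1/3$. ∎

### 6.3. Test measures

We shall extend systems using the following measures. Let $\Omega=\prod_k\{-1,1\}^{M_k}$, a copy of $2^{\mathbb N}$ with its product measure. Given an $m$-system and $s\in\Omega$, put
$$
\mu_j^s=\sum_k\frac{\alpha_j(k)}{M_k}\sum_ys_{ky}\,h_{ky}\pi_{ky}.
$$
This measure depends only on $(s_k)_{k\in J_j}$. Since the cells are disjoint,
$$
\sum_k\alpha_j(k)\Gamma_k\le\|\mu_j^s\|\le1 .
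$$
For different $j$ these measures are carried by disjoint sets, whose $\lambda$-measures must tend to zero. So (G) and (S2) imply:
$$
\text{for every }s\in\Omega,\text{ no subsequence of }(\mu_j^s)_j\text{ tends to zero pointwise on }R.
\tag{6.5}
$$

## 7. Proofs of the theorems

**Lemma 7.1.** *Assume* (PC) *and $(*)$. If there is an $m$-system, then there is an $(m+1)$-system.*

*Proof.* By (6.5), for each $s\in\Omega$ we can choose $a_s\in R\cap\mathcal U$ with
$$
\limsup_j\operatorname{Re}\mu_j^s(a_s)>0 .
\tag{7.1}
$$

*Step 1: measurability.* Let $(f_\iota)$ be an orthonormal basis of $L^2(\lambda)$. The sets $\{s:\pm\langle a_s,f_\iota\rangle>q\}$, with $q$ a positive rational, form a point-countable family. By (PC), they are all measurable for some extension $P$ of the product measure. Then $s\mapsto\langle a_s,f\rangle$ is measurable for every $f\in L^2(\lambda)$. Approximating densities in $L^1(\lambda)$, we see that $s\mapsto\nu(a_s)$ is measurable for every $\nu\ll\lambda$. In particular, $\mu_j^s(a_s)$ and $e_j(aa_s)$ are measurable in $s$.

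*Step 2: simple approximations.* For each $k$ we find a simple measurable map $b_k:\Omega\to\mathcal U$ such that
$$
\int\big|\nu\big(f\,(a_s-b_k(s))\big)\big|\,dP(s)\le4^{-k}
\tag{7.2}
$$
for all $f\in\mathcal U$ and all $\nu\in\{\psi_k,\pi_{k1},\dots,\pi_{kM_k}\}$.

Work in $L^2(\lambda_k)$, with an orthonormal basis $(f'_\iota)$. Since $\sum_\iota\int\langle a_s,f'_\iota\rangle^2\,dP\le1$, all but countably many of these coordinates vanish almost surely. Let $\mathcal F$ be a countably generated $\sigma$-algebra of Borel sets for which the exceptional basis vectors are measurable. Let $a_s^\circ$ be the conditional expectation of $a_s$ on $\mathcal F$ with respect to $\lambda_k$.

For any fixed $h\in L^2(\lambda_k)$, the vector $h-\mathbb E_{\lambda_k}[h\mid\mathcal F]$ is a countable combination of non-exceptional basis vectors. Hence
$$
\langle a_s-a_s^\circ,h\rangle=0\quad\text{for $P$-almost every }s .
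$$
The map $s\mapsto a_s^\circ$ is bounded and weakly measurable, and it has separable range. By Pettis's measurability theorem, it can be approximated in $L^1(P;L^2(\lambda_k))$ by simple maps with values in its range. These values have representatives in $\mathcal U$. Each of the finitely many measures $\nu$ has bounded density with respect to $\lambda_k$. A sufficiently close approximation therefore satisfies (7.2).

*Step 3: the new system.* By (7.1), there are $\gamma,p>0$ such that, with probability greater than $2p$, we have $\operatorname{Re}\mu_j^s(a_s)>\gamma$ for infinitely many $j$. Choose finite intervals $I_1<I_2<\cdots$ with $\sum_{j\ge\min I_1}2^{-j}<p$ and
$$
P\{s:\operatorname{Re}\mu_j^s(a_s)>\gamma\text{ for some }j\in I_l\}>2p .
$$
For $j\in I_l$, let $F_j$ be the event that $j$ is the first such index in $I_l$. Delete from $I_l$ all $j$ with $P(F_j)<2^{-j}$. The remaining indices satisfy $p_l:=\sum_{j\in I_l}P(F_j)\ge p$. Put
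$$
\alpha_l'=\sum_{j\in I_l}\frac{P(F_j)}{p_l}\,\alpha_j .
$$

For $j\in I_l$ and $k\in J_j$, keep the $m$ old pairs at level $k$. Add an independent pair with the law of $(b_k(s),s_k)$ under $P(\cdot\mid F_j)$. This is an $(M_k,2^k)$-pair, because $P(F_j)\ge2^{-j}\ge2^{-k}$. For the same reason, conditioning on $F_j$ turns the bound in (7.2) into at most $2^{-k}\le2^{-l}$.

Use primes for the quantities of the new system. Applying (7.2) with $\nu=\pi_{ky}$ and $f=h_{ky}$, we get
$$
\sum_k\alpha_l'(k)\Gamma_k'\ \ge\ \frac1{p_l}\sum_{j\in I_l}\int_{F_j}\operatorname{Re}\mu_j^s(a_s)\,dP-2^{-l}\ \ge\ \gamma-2^{-l}.
$$
This is (S2).

Let $a\in R\cap\mathcal U$. Applying (7.2) with $\nu=\psi_k$ and $f$ ranging over the values of $a\Pi_k$, we get
$$
e_l'(a)\ \le\ \frac1{p_l}\sum_{j\in I_l}\int_{F_j}e_j(aa_s)\,dP+2^{-l}\ \le\ \frac1p\int\sup_{j\ge l}e_j(aa_s)\,dP+2^{-l}.
$$
Since $R$ is an algebra, $aa_s\in R\cap\mathcal U$. Thus $e_j(aa_s)\to0$ for every $s$, and dominated convergence gives (S1). ∎

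**Proof of Theorem B.** Suppose that an unbounded sequence of measures is pointwise bounded on $R$. Pass to a subsequence whose norms are positive and tend to infinity, and divide each measure by the square root of its norm. This gives $(*)$. Starting from the $0$-system and applying Lemma 7.1 three times, we obtain a $3$-system. This contradicts Proposition 6.1. ∎

**Proof of Theorem A.** By Proposition 2.1, (PC) holds in the extension. Let $\mathcal A$ have the Grothendieck property there, and put $K=\operatorname{St}\mathcal A$. The span $R$ of the characteristic functions of clopen sets is a dense subalgebra of $C(K)$. Bounded finitely additive measures on $\mathcal A$ correspond isometrically to Radon measures on $K$. A sequence that is pointwise bounded on $\mathcal A$ is pointwise bounded on $R$, so it is norm bounded by Theorem B.

The implication fails under CH by Talagrand's theorem [14]. Independence follows. ∎

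**Proof of Theorem C.** Let $T:E\to C(K)$ be the homomorphism, and put $R=T(E)$. If $T$ is not onto, then $T^*$ is not bounded below. So there are measures with $\|\varphi_n\|\to\infty$ and $\|T^*\varphi_n\|\to0$, and $(*)$ holds. Put
$$
R_N=\{Tx:\|x\|\le N\}\cap\mathcal U .
$$
We construct, by induction on $m$, an $m$-system in which all the $G_i^k$ take values in a single $R_N$. For such data (S1) is automatic, because
$$
|\psi_k((Tx)\Pi_k)|\le\|T^*\psi_k\|\,\|x\|\,N^m .
$$

Suppose an $m$-system of this kind is given. We claim that there is $N$ such that, for infinitely many $j$,
$$
\text{for every }s\in\Omega\text{ there is }a_{j,s}\in R_N\text{ with }\operatorname{Re}\mu_j^s(a_{j,s})>1/N .
\tag{7.3}
$$
Otherwise, choose $j_1<j_2<\cdots$ so that (7.3) fails for each pair $(N,j_N)$. The sets $J_{j_N}$ are disjoint, so a single $s$ witnesses all these failures. As $R_N$ is balanced, $|\mu^s_{j_N}(a)|\le1/N$ for all $a\in R_N$. This contradicts (6.5).

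Retain only the indices $j$ satisfying (7.3), and choose $a_{j,s}$ to depend only on $(s_k)_{k\in J_j}$. At each level $k\in J_j$, add an independent pair with the law of $(a_{j,s},s_k)$ for uniformly distributed $s$. The new value of $\sum_k\alpha_j(k)\Gamma_k$ is the mean of $\operatorname{Re}\mu_j^s(a_{j,s})$, which exceeds $1/N$. Thus (S2) holds, and the induction is complete.

For $m=3$ this contradicts Proposition 6.1. ∎
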